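\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{On conformal measures and ratio limits\\ for arbitrary group extensions}
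\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We prove a Perron-Frobenius-Ruelle theorem for all transitive group extensions of topological Markov chains with the b.i.p.\ property. No tightness assumption is needed, and the conformal measures and harmonic functions arise as limit points of the normalised iterates of the Ruelle operator. These iterates converge for amenable groups, but not in general: we construct a symmetric, aperiodic, finitely supported random walk without the strong ratio limit property. We also extend Varopoulos' theorem on recurrent groups to group extensions.
\end{abstract}

\section{Introduction}

Perron's theorem on positive matrices and its extension to transfer operators by Ruelle (\cite{Ru}) make two assertions. The leading eigenvalue has a positive eigenfunction and an eigenmeasure, and the normalised iterates of the operator converge to their product. Both remain true for shifts $(\Sigma,\theta)$ over countable alphabets with the big images and preimages (b.i.p.) property (\cite{MU,Sa}). This note determines what is left of them for the group extensions
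\[ T:\Sigma\times G\to\Sigma\times G,\quad (x,g)\mapsto(\theta x,g\psi(x)) \]
of such shifts, where $G$ is a countable group. Write $\cL$ for the Ruelle operator of $T$, $\cZ_n$ for the weight of the orbits which return to their fibre at time $n$, and $\rho$ for the growth rate of $\cZ_n$.

The first assertion was taken up by Stadlbauer (\cite[Theorem 5.1]{St}). Using the method of Patterson and Denker-Urba\'nski (\cite{DU}), he obtained a family of equivalent $\sigma$-finite measures with $\cL^*\nu_z=\rho\nu_z$ whose densities are $\rho$-harmonic in $z$. The measures are subsequential limits of weighted Abel means, and the construction rests on a tightness hypothesis, property (C), which is clear for finite alphabets. The Martin boundary theories developed afterwards concern locally compact shifts (\cite{Shw,BS}).

Less is known about the second assertion. For aperiodic random walks, Gerl proved that $\cZ_{n+1}/\cZ_n\to\rho$ (\cite{Ge,Wo2}). The ratios $\mu^{*n}(g)/\mu^{*n}(\id)$ converge on finitely generated amenable groups (Avez \cite{Av} for symmetric $\mu$, Dougall and Sharp \cite{DS2} without symmetry), and for symmetric, finitely supported walks on hyperbolic groups (\cite{Go}). Their convergence is known as the \emph{strong ratio limit property}, and whether it always holds is recorded as unknown in \cite[Section 3]{DGP}. For extensions of Gibbs-Markov maps, Gomez and Terhesiu (\cite{GT}) obtained ratio limits from an abstract condition, which they verified for finite and certain abelian groups under a symmetry assumption.

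Our main result (Theorem \ref{thm:main}) holds for every transitive extension. If, for simplicity, $T$ is aperiodic, it says that $\cZ_{n+1}/\cZ_n\to\rho$, that $(\cL^n/\cZ_n)$ is precompact, and that \emph{every} limit point is a family of conformal measures with the properties described above. So neither property (C) nor any averaging is required. In fact, property (C) is always satisfied (Theorem \ref{thm:C}), and may be deleted from all statements in \cite{St}.

One would now like to remove the subsequences as well. This is possible if $G$ is amenable, and amenability is equivalent to the limit being of rank one (Theorem \ref{thm:amenable}). In general it is impossible, even for a finite alphabet and independent, symmetric increments: Theorem \ref{thm:example} provides a finitely generated group with a symmetric, aperiodic, finitely supported random walk for which the strong ratio limit property fails.

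Finally, it was conjectured in \cite[Remark 3.1]{St} that Varopoulos' classification of recurrent groups carries over to group extensions. Recurrence was known to imply amenability (\cite{Ja}). We prove the conjecture in Theorem \ref{thm:recurrent}: if $T$ is conservative with respect to some conformal measure, then each finitely generated subgroup of $G$ is virtually $\Z^d$ with $d\le2$.

The positive results are based on a regeneration scheme, in the spirit of Lalley (\cite{La}) and of the coupling argument in \cite{KKM}. It replaces $\cL^n$ on a long cylinder by a renewal process on $G$, with a relative error which is arbitrarily small and \emph{uniform in $n$}. Tightness comes from the invariance of closed orbits under rotation. The counterexample combines a phase transition on free products with a category argument in the space of marked groups.

\section{Topological Markov chains and their group extensions}

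Let $(\Sigma,\theta)$ be a one-sided topological Markov chain over a countable alphabet $\cW$ with at least two letters. All words are admissible, $\cW^n$ is the set of words of length $n$, and $[w]$ is the cylinder of $w$. We use the metric $d(x,y)=r^{\min\{i:x_i\ne y_i\}-1}$ with $r\in(0,1)$. We assume the \emph{b.i.p.\ property}: $\theta$ is topologically mixing, and there is a finite set $\cI\subset\cW$ which contains a successor and a predecessor of each letter. We write $a=e^{\pm\delta}b$ for $e^{-\delta}b\le a\le e^\delta b$.

\paragraph{Potentials.} We fix $\varphi:\Sigma\to(0,\infty)$ such that $\log\varphi$ is Lipschitz on each cylinder $[a]$, $a\in\cW$, with a common constant, and such that $L_\varphi\1$ is bounded, where $L_\varphi f(x)=\sum_{\theta y=x}\varphi(y)f(y)$. This covers Gibbs-Markov maps with the b.i.p.\ property. Put $\Phi_w(x)=\prod_{k<|w|}\varphi(\theta^k(wx))$ if $wx\in\Sigma$, and $\Phi_w(x)=0$ otherwise. There is a constant $C_\varphi$ with
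\begin{equation}\label{eq:dist}
\Phi_w(x)=e^{\pm C_\varphi d(x,y)}\Phi_w(y)\quad\text{whenever } wx,wy\in\Sigma .
\end{equation}
Hence $\|w\|:=\sup\Phi_w$ satisfies $e^{-2C_\varphi}\|v\|\|w\|\le\|vw\|\le\|v\|\|w\|$ for each word $vw$. Moreover, $\sum_{a\in\cW}\|a\|\le e^{C_\varphi}|\cI|\,\|L_\varphi\1\|_\infty<\infty$.

\paragraph{Group extensions.} Let $G$ be a countable group and let $\psi:\Sigma\to G$ depend on the first letter only. Set $\psi_w=\psi_{w_1}\cdots\psi_{w_n}$, $X=\Sigma\times G$ and $[w,g]=[w]\times\{g\}$, and call $X_g=\Sigma\times\{g\}$ a \emph{fibre}. The Ruelle operator of $T$ is given by
\[ \cL^nf(x,g)=\sum_{w\in\cW^n}\Phi_w(x)f(wx,g\psi_w^{-1}), \]
and it commutes with the action $\gamma(x,g)=(x,\gamma g)$ of $G$. A measure $\nu$ with $\cL^*\nu=\lambda\nu$ for some $\lambda>0$ is called \emph{conformal}, and a function $h$ with $\cL h=\lambda h$ is called \emph{$\lambda$-harmonic}.

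Our only assumption on $T$ is that it is topologically transitive. Thus $T$ is an irreducible Markov shift over $\cW\times G$, and we denote its period by $p$. The lengths of the paths between two given states lie in one residue class modulo $p$, and all large integers in that class occur. By connecting the elements of $\cI$ with each other, we find for each $g\in G$ a \emph{finite} set $\cT_g$ of words $t$ with $\psi_t=g$ such that, for any letters $a,b$, the word $atb$ is admissible for some $t\in\cT_g$. We fix $\xi\in\Sigma$ and set
\[ \cZ_n=\cL^n\1_{X_\id}(\xi,\id),\qquad \rho=\limsup_n\cZ_n^{1/n},\qquad S_n(g)=\sum_{w\in\cW^n,\ \psi_w=g}\|w\|, \]
with $S_0=\1_{\{\id\}}$. Note that $0<\rho<\infty$ and that $\cL^n\1_{X_g}(x,g')\le S_n(g^{-1}g')$.

\begin{lemma}\label{lem:compare}
For each word $u$ and each $\gamma\in G$ there are $C,N$ such that, for all $x,y\in\Sigma$, $g,g'\in G$ and all words $v$,
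\begin{align}
S_n(g)&\le C\sum_{j=1}^N\cL^{n+j}\1_{[u,\id]}(x,g\gamma) &&(n\ge0),\label{eq:comp1}\\
\cL^n\1_{[v,g']}(x,g)&\le C\sum_{j=1}^N\cL^{n+j}\1_{[v,g']}(y,g\gamma)&&(n\ge|v|).\label{eq:comp2}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{eq:comp1}, send $w\in\cW^n$ to a word $utwt'$ which can be followed by $x$, where $t\in\cT_{\psi_u^{-1}}$ and $t'\in\cT_\gamma$. For \eqref{eq:comp2}, send $w$ to a word $wt'$ which can be followed by $y$, where $t'\in\cT_\gamma$. Both maps are bounded-to-one and change the weights by bounded factors.
\end{proof}

In particular, $\cL^n\1_{[u,\id]}(x,\id)$ has upper growth rate $\rho$, and that of $S_n(g)$ is at most $\rho$. We show next that a penalty on the visits to $[u]$ lowers this rate.

\begin{lemma}\label{lem:gap}
Let $u$ be a word, $V=1-\frac12\1_{[u]\times G}$ and $\cL_Vf=\cL(Vf)$. Then, for all $x\in\Sigma$, we have $\limsup_n(\cL_V^n\1_{X_\id}(x,\id))^{1/n}<\rho$.
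\end{lemma}

\begin{proof}
For $\rho<\lambda\le2\rho$, the function $H=\sum_{n\ge0}\lambda^{-n}\cL^n\1_{X_\id}$ is finite and $\cL H\le\lambda H$. By \eqref{eq:comp1}, $H(x,g)\le C'H(y,g)$ with $C'$ independent of $\lambda,x,y,g$. Given $x$, choose $v=ut$ with $t\in\cT_{\psi_u^{-1}}$ and $vx\in\Sigma$. As $\psi_v=\id$ and $V(vx,g)=\frac12$,
\[ \cL_V^{|v|}H(x,g)\le\cL^{|v|}H(x,g)-\tfrac12\Phi_v(x)H(vx,g)\le(1-c)\lambda^{|v|}H(x,g), \]
where $c\in(0,1)$ does not depend on $\lambda,x,g$. If $N$ bounds the lengths of the finitely many $v$, then $\cL_V^NH\le(1-c)\lambda^NH$. Since $\1_{X_\id}\le H$, the rate is at most $(1-c)^{1/N}\lambda$. Now let $\lambda\searrow\rho$.
\end{proof}

\section{Regeneration}\label{sec:reg}

For a word $u$, let $\cB=\cB_u$ be the set of non-empty words $w$ such that $wu$ is admissible and begins with $u$. For $x\in[u]$, we have $wx\in[u]$ if and only if $w\in\cB$. The set $\cB$ is closed under concatenation, and $w\in\cB$ factors uniquely into
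\[ j(w)=\#\{0\le i<|w|:\theta^i(wx)\in[u]\} \]
irreducible elements. So $w$ has $2^{j(w)-1}$ factorisations $w=w^1\cdots w^k$ in $\cB$. By transitivity, $\{\psi_w:w\in\cB\}=G$. The lengths of the $w\in\cB$ with $\psi_w=\id$ are multiples of $p$, and all large multiples occur.

For $0<\eps\le1/8$, we call $u$ \emph{$\eps$-regular} if $\exp(2C_\varphi r^{|u|})\le1+\eps$ and $r^{|w|}\le\eps/2$ for all $w\in\cB_u$. We call it \emph{regular} if this holds for some $\eps$. If $w\in\cB_u$, then $u_{i+|w|}=u_i$ for all $i\le|u|-|w|$. Hence, if $u_\eps$ is a sufficiently long initial segment of a non-periodic point, every word which contains $u_\eps$ is $\eps$-regular.

\begin{proposition}\label{prop:reg}
If $u$ is $\eps$-regular, there is $q:\cB\to(0,\infty)$ such that, for all $w\in\cB$ and $x\in[u]$, we have $q(w)\le4^{1-j(w)}\Phi_w(x)$ and
\[ (1-2\eps)\Phi_w(x)\le\sum_{w=w^1\cdots w^k}q(w^1)\cdots q(w^k)\le\Phi_w(x). \]
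\end{proposition}

\begin{proof}
We define functions $F_w$ on $[u]$ and numbers $q(w)=(1-\eps)\inf F_w$ by induction on $j(w)$. For irreducible $w'$ and $w\in\cB$, put
\[ F_{w'}=\Phi_{w'},\qquad F_{ww'}(x)=\Phi_{w'}(x)\big(F_w(w'x)-q(w)\big). \]
We claim that $F_w>0$ and that $\log F_w$ is $2C_\varphi$-Lipschitz. For irreducible words this is \eqref{eq:dist}. If it holds for $w$, then $F_w-q(w)\ge\eps F_w$, so $\log(F_w-q(w))$ is $2C_\varphi/\eps$-Lipschitz. Therefore $\log F_{ww'}$ has Lipschitz constant at most $C_\varphi+2C_\varphi r^{|w'|}/\eps\le2C_\varphi$, and the claim follows.

As $[u]$ has diameter at most $r^{|u|}$, the claim gives $\sup F_w\le(1+\eps)\inf F_w$, and hence $(1-2\eps)F_w\le q(w)\le F_w$. By induction, $F_w\le(2\eps)^{j(w)-1}\Phi_w$, which proves the first assertion. The second follows from
\[ \Phi_w=\sum_{w=w^1\cdots w^k}q(w^1)\cdots q(w^{k-1})F_{w^k}\quad\text{on }[u]. \]
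This identity is obtained by induction from $\Phi_{ww'}(x)=\Phi_w(w'x)\Phi_{w'}(x)$ and the relation $F_{w^k}(w'x)\Phi_{w'}(x)=F_{w^kw'}(x)+q(w^k)F_{w'}(x)$ for irreducible $w'$.
\end{proof}

Let $U_n(g)=U^u_n(g)$ be the sum of $q(w^1)\cdots q(w^k)$ over all tuples in $\cB^k$, $k\ge0$, of total length $n$ and with $\psi_{w^1}\cdots\psi_{w^k}=g$. By the proposition,
\begin{equation}\label{eq:U}
U_n(g)\le\cL^n\1_{[u,\id]}(x,g)\le(1-2\eps)^{-1}U_n(g)\qquad(x\in[u]).
\end{equation}
Since $U_{m+n}(\id)\ge U_m(\id)U_n(\id)$, it follows that $U_n(\id)^{1/n}\to\rho$ along $p\N$.

We call $h:G\to(0,\infty)$ \emph{excessive} if $h(\id)=1$ and
\begin{equation}\label{eq:exc}
\sum_{w\in\cB}\rho^{-|w|}q(w)h(g\psi_w)\le h(g)\quad\text{for all }g\in G.
\end{equation}
Such functions exist. Indeed, for $\lambda>\rho$, the function $h_\lambda(g)=\sum_n\lambda^{-n}U_n(g^{-1})$ satisfies \eqref{eq:exc} with $\lambda$ in place of $\rho$. Keeping a single term of that inequality shows that, for each $g$, the ratio $h_\lambda(g)/h_\lambda(\id)$ stays bounded away from $0$ and $\infty$ as $\lambda\searrow\rho$. By Fatou's lemma, every pointwise limit point is excessive.

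The next proof combines the $h$-process used by Gerl (see \cite{Wo2}) with a large deviation argument for closed paths, an approach taken in \cite{DS2} for amenable groups.

\begin{proposition}\label{prop:ratio}
Let $h$ be excessive and let $w\in\cB$ be such that $c=h(g\psi_w)/h(g)$ does not depend on $g$. Then $U_{n-|w|}(\psi_w^{-1})/U_n(\id)\to c\rho^{-|w|}$ as $n\to\infty$ in $p\N$.
\end{proposition}

\begin{proof}
Let $P_n$ be the probability on the tuples counted by $U_n(\id)$ which is proportional to their weights. Let $K$ be the number of entries of a tuple and $N$ the number of entries equal to $w$.

Fix $x\in[u]$. A tuple with $k$ entries and concatenation $v$ has weight at most $4^{k-j(v)}\Phi_v(x)$, and at most $2^{j(v)}$ tuples have concatenation $v$. Hence
\[ U_n(\id)P_n(K\le\delta n)\le4^{\delta n}\sum_{v\in\cB\cap\cW^n,\ \psi_v=\id}2^{-j(v)}\Phi_v(x)\le4^{\delta n}\cL_V^n\1_{X_\id}(x,\id). \]
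By Lemma \ref{lem:gap}, we can fix $\delta>0$ with $P_n(K\le\delta n)\to0$.

Now consider the process which starts at $\id$ and, when at $g$, selects $v\in\cB$ with probability $\rho^{-|v|}q(v)h(g\psi_v)/h(g)$ and moves to $g\psi_v$. It is killed with the remaining probability. It begins with a given tuple in the support of $P_n$ with probability $\rho^{-n}q(w^1)\cdots q(w^k)$. At each step it selects $w$ with probability $\pi=c\rho^{-|w|}q(w)$, whatever its past. If we continue by tossing $\pi$-coins after it is killed, the selections of $w$ form a Bernoulli sequence. So Hoeffding's inequality gives, for $\eta>0$,
\[ \rho^{-n}U_n(\id)\,P_n(K=k,\ |N/k-\pi|>\eta)\le2e^{-2\eta^2k}. \]
We sum over $k>\delta n$ and use $\rho^{-n}U_n(\id)=e^{o(n)}$. It follows that $N/K\to\pi$ in probability, and hence in mean. On the other hand, $P_n$ is invariant under cyclic rotation of the tuples, since $\id$ is only conjugate to itself. Therefore the mean of $N/K$ is
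\[ P_n(w^K=w)=q(w)U_{n-|w|}(\psi_w^{-1})/U_n(\id).\qedhere \]
\end{proof}

To absorb the period, put $\bar U_n(g)=\sum_{j=0}^{p-1}\rho^{-j}U_{n+j}(g)$. By a \emph{character} we mean a homomorphism $G\to(0,\infty)$.

\begin{corollary}\label{cor:ratio}
We have $\bar U_{n+1}(\id)/\bar U_n(\id)\to\rho$. If a character $\chi$ is excessive, then $\bar U_n(\gamma^{-1})/\bar U_n(\id)\to\chi(\gamma)$ for all $\gamma\in G$.
\end{corollary}

\begin{proof}
Proposition \ref{prop:ratio} applies with $c=1$ if $\psi_w=\id$. Two such words whose lengths differ by $p$ give $U_{n+p}(\id)/U_n(\id)\to\rho^p$ along $p\N$, which is the first assertion. For the second, apply the proposition to some $w$ with $\psi_w=\gamma$, and note that $U_m(\gamma^{-1})=0$ unless $p$ divides $m+|w|$.
\end{proof}

\section{Conformal $\sigma$-finite measures: tightness}

We fix a regular word $u_0$ and use $R_n=\bar U^{u_0}_n(\id)$ as a reference sequence. It is eventually positive and $R_{n+1}/R_n\to\rho$. Moreover, $U_n^{u_0}(\id)$ equals $R_n$ if $p$ divides $n$ and vanishes otherwise.

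\begin{lemma}\label{lem:tight}
Let $g\in G$.
\begin{enumerate}
\item We have $S_n(g)=O(R_n)$.
\item For each word $v$ and $z\in X$ there are $c>0$ and a residue class modulo $p$ such that $\cL^n\1_{[v,g]}(z)\ge cR_n$ for large $n$ in the class, and $\cL^n\1_{[v,g]}(z)=0$ for $n\ge1$ outside it.
\item For each $\eta>0$ there is a finite set $F\subset\cW$ such that, for all large $n$ and all $i\le n$,
\[ \sum_{w\in\cW^n,\ \psi_w=g,\ w_i\notin F}\|w\|\le\eta R_n. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from \eqref{eq:comp1} with $\gamma=g^{-1}$ and \eqref{eq:U}.

For part 2, let $z=(x,g')$. Choose $t$ such that $vtu_0$ is admissible and $\psi_{vt}=\id$. Choose $t'$ with the same first letter as $u_0$ such that $t'x\in\Sigma$ and $\psi_{t'}=g^{-1}g'$. The words $vtwt'$ with $w\in\cB_{u_0}$ and $\psi_w=\id$ contribute at least a constant times $U^{u_0}_{n-\ell}(\id)$, where $\ell=|v|+|t|+|t'|$. For $n\not\equiv\ell$, there is no path of length $n$ from the state $(v_1,g)$ to the state $(x_1,g')$.

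For part 3, let $\Gamma_m$ be the set of $w\in\cW^m$ with $ww$ admissible and $\psi_w=\id$, and set $\omega(w)=\Phi_w(www\ldots)$. Both $\Gamma_m$ and $\omega$ are invariant under cyclic rotation. Let $A=\max\{1,\sum_a\|a\|\}$ and $A_F=\sum_{a\notin F}\|a\|$. Given $\delta>0$, choose $F$ so large that $A_F\le1$ and $2AA_F^\delta<\rho$. Then, for all $i\le m$,
\[ \sum_{w\in\Gamma_m,\ w_i\notin F}\omega(w)=\sum_{w\in\Gamma_m}\omega(w)\frac{\#\{l:w_l\notin F\}}{m}\le\delta S_m(\id)+2^mA^mA_F^{\delta m}. \]
Here the last term bounds the total weight of all words with at least $\delta m$ letters outside $F$, and it is $o(R_m)$. Each $w\in\cW^n$ with $\psi_w=g$ extends to some $wt\in\Gamma_{n+|t|}$ with $t\in\cT_{g^{-1}}$, and $\|w\|/\omega(wt)$ is bounded. Part 3 now follows from part 1 by taking $\delta$ small.
\end{proof}

Recall property (C) from \cite[Section 4]{St}. There, $(b_n)$ is a slowly increasing positive sequence such that $\mathcal P(s)=\sum_nb_ns^{-n}\cZ_n$ converges exactly for $s>\rho$. The property asks that the restrictions to $X_\id$ of
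\[ m_s=\frac1{\mathcal P(s)}\sum_{n\ge1}b_ns^{-n}(\cL^n)^*\delta_{(\xi,\id)} \]
converge weakly to a probability measure along some sequence $s_k\searrow\rho$.

\begin{theorem}\label{thm:C}
For each $z\in X$ and $g\in G$, the restrictions to $X_g$ of the measures $R_n^{-1}(\cL^n)^*\delta_z$, where $R_n>0$, are bounded and tight. Property (C) holds for every choice of $(b_n)$.
\end{theorem}

\begin{proof}
Boundedness is part 1 of Lemma \ref{lem:tight}. By part 3, for $\eta>0$ and $i\in\N$ there is a finite set $F_i$ such that $\{(y,g):y_i\notin F_i\}$ has mass at most $2^{-i}\eta$ for all $n$. (The finitely many small $n$ are handled by enlarging $F_i$.) Since $\{y\in\Sigma:y_i\in F_i\ \forall i\}$ is compact, the measures are tight.

By part 2, $\cZ_n\ge cR_n$ for all large $n$ with $\cZ_n>0$. Hence the probability measures $\cZ_n^{-1}(\cL^n)^*\delta_{(\xi,\id)}|_{X_\id}$ are tight, and so are their convex combinations $m_s|_{X_\id}$. Prohorov's theorem gives property (C).
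\end{proof}

\section{The Ruelle-Perron-Frobenius theorem for group extensions}

Let $\cC$ be the space of bounded continuous functions on $X$ which vanish outside finitely many fibres, and put
\[ \cM_n=\sum_{j=0}^{p-1}\rho^{-j}\cL^{n+j},\qquad Z_n=\cM_n\1_{X_\id}(\xi,\id). \]
If $T$ is aperiodic, then $\cM_n=\cL^n$ and $Z_n=\cZ_n$. By Lemma \ref{lem:tight}, $Z_n/R_n$ is eventually bounded away from $0$ and $\infty$.

\begin{theorem}\label{thm:main}
Let $(X,T)$ be a topologically transitive group extension of a topological Markov chain with the b.i.p.\ property, and let $\varphi$ be as in Section 2. Then $Z_{n+1}/Z_n\to\rho$, and each sequence of integers tending to infinity has a subsequence $(n_k)$ for which there are measures $\nu_z$ with
\begin{equation}\label{eq:limit}
\lim_{k\to\infty}\frac{\cM_{n_k}f(z)}{Z_{n_k}}=\int f\,d\nu_z\qquad\text{for all }f\in\cC,\ z\in X.
\end{equation}
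Every such limit family $(\nu_z)$ has the following properties.
\begin{enumerate}
\item Each $\nu_z$ is finite on fibres and positive on cylinders, and $\cL^*\nu_z=\rho\nu_z$. Moreover, $\nu_{\gamma z}(\gamma A)=\nu_z(A)$ for all $\gamma\in G$ and all Borel sets $A$.
\item For each Borel set $A$, the function $z\mapsto\nu_z(A)$ is $\rho$-harmonic.
\item There are constants $D$ and $C_\gamma$ such that $\nu_{(x,g)}\le e^{Dd(x,y)}\nu_{(y,g)}$ and $\nu_{(x,g)}\le C_\gamma\nu_{(y,g\gamma)}$ for all $x,y,g,\gamma$. In particular, all $\nu_z$ are equivalent to $\nu=\nu_{(\xi,\id)}$.
\item There is a version $\K(z,\cdot)$ of $d\nu_z/d\nu$ such that, for every $\zeta\in X$, the function $\log\K(\cdot,\zeta)$ is $D$-Lipschitz on each fibre and $\K(\cdot,T\zeta)=\K(\cdot,\zeta)$. For $\nu$-a.e.\ $\zeta$, the function $\K(\cdot,\zeta)$ is $\rho$-harmonic.
\end{enumerate}
\end{theorem}

\begin{remark}
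For a probability measure $\mu$ on $X$, put $\nu_\mu=\int\nu_z\,d\mu(z)$ and $\K(\mu,\zeta)=\int\K(z,\zeta)\,d\mu(z)$. Then $\K(\mu,\cdot)$ is $T$-invariant and $\K(\cL^*\mu,\cdot)=\rho\K(\mu,\cdot)$ a.e. On a fibre, $\K(\cdot,\zeta)$ has Lipschitz constant at most $De^D\inf\K(\cdot,\zeta)$. So $\log\K(\mu,\zeta)$ is $De^D$-Lipschitz in $\mu$ with respect to the Vaserstein distance on that fibre. These are the three conclusions of \cite[Theorem 5.1]{St}. If $\mu$ is carried by finitely many fibres, then $\nu_\mu$ is finite on fibres, and it is the limit of $Z_{n_k}^{-1}\cM_{n_k}^*\mu$ by bounded convergence.
\end{remark}

The following lemma transfers the results of Section \ref{sec:reg} to arbitrary cylinders and points.

\begin{lemma}\label{lem:local}
For $x\in\Sigma$, a cylinder $[v,g]$ and $\eta>0$, there are a regular word $u$, $\ell\in\N$ and $c>0$ such that, for all $\gamma\in G$ and $n\ge|v|$,
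\[ \cM_n\1_{[v,\gamma g]}(x,\id)=c\,e^{\pm(C_\varphi r^{|v|}+\eta)}\,\bar U^u_{n+\ell}(\gamma^{-1}). \]
\end{lemma}

\begin{proof}
Let $v'=x_1\ldots x_k$. By transitivity, there is a word $t$ containing $u_\eps$ such that $u=v'tv$ is admissible and $\psi_{v't}=g$. Then $u$ is $\eps$-regular. With $\ell=|v't|$, we have $\cL^\ell\1_{[u,\gamma]}=\Phi_{v't}\1_{[v,\gamma g]}$, and $\Phi_{v't}=c^{-1}e^{\pm C_\varphi r^{|v|}}$ on $[v]$ for some $c>0$. Take $x'\in[u]$. By \eqref{eq:dist},
\[ \cL^n\1_{[v,\gamma g]}(x,\id)=e^{\pm C_\varphi r^k}\cL^n\1_{[v,\gamma g]}(x',\id)=c\,e^{\pm C_\varphi(r^k+r^{|v|})}\cL^{n+\ell}\1_{[u,\id]}(x',\gamma^{-1}). \]
The lemma follows from \eqref{eq:U} if $k$ is large and $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with the existence of limits. By Theorem \ref{thm:C} and a diagonal argument, there is a subsequence such that \eqref{eq:limit} holds for all $z$ in a countable dense set. If $x_1=y_1$ and $n\ge|v|$, then \eqref{eq:dist} gives
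\begin{equation}\label{eq:equi}
\cL^n\1_{[v,g']}(x,g)=e^{\pm C_\varphi d(x,y)}\cL^n\1_{[v,g']}(y,g).
\end{equation}
So the limit exists for all $z$ if $f$ is the indicator of a cylinder. Cylinders are open and closed and determine a measure, so tightness yields \eqref{eq:limit} in general.

We now show that the limit does not change if $n_k$ is replaced by $n_k+1$. Fix $z$ and let $\tilde\nu$ be a limit point, on each fibre, of $(\rho Z_{n_k})^{-1}\cM_{n_k+1}^*\delta_z$. It exists by Theorem \ref{thm:C}. By equivariance we may assume $z\in X_\id$. Lemma \ref{lem:local} with $\gamma=\id$ and Corollary \ref{cor:ratio} give
\[ \tilde\nu([v,g])=e^{\pm2C_\varphi r^{|v|}}\nu_z([v,g]). \]
We split a given cylinder into cylinders of length $m$, sum, and let $m\to\infty$. This shows that $\tilde\nu=\nu_z$. Taking $z=(\xi,\id)$ and $f=\1_{X_\id}$, we get $Z_{n_k+1}/Z_{n_k}\to\rho$. The initial sequence was arbitrary, so $Z_{n+1}/Z_n\to\rho$. By iteration, \eqref{eq:limit} holds with the same limit along $(n_k+j)$, for each $j\in\N$.

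In part 1, finiteness and positivity follow from Lemma \ref{lem:tight}, and equivariance is clear. If $f=\1_{[av,g]}$ with a letter $a$ and a non-empty word $v$, then $\cL f=\Phi_a\1_{[v,g\psi_a]}\in\cC$. Since $\cM_n\cL f=\cM_{n+1}f$, we get $\nu_z(\cL f)=\rho\nu_z(f)$. These cylinders determine both measures, so $\cL^*\nu_z=\rho\nu_z$.

For part 2, let $f$ be the indicator of a cylinder and write
\[ \cM_{n+1}f(x,g)=\sum_{a\in\cW}\Phi_a(x)\,\cM_nf(ax,g\psi_a^{-1}). \]
Apply part 3 of Lemma \ref{lem:tight} to the \emph{last} letter. For a suitable finite set $F$ and all large $n$, the terms with $a\notin F$ contribute at most $\eta Z_n$. Hence we may pass to the limit in the sum. This proves part 2 for cylinders, and it extends to Borel sets because both sides are measures.

The inequalities in part 3 hold on cylinders by \eqref{eq:equi} and \eqref{eq:comp2}, where the latter also covers the case $x_1\ne y_1$ of the first one. They extend to Borel sets by regularity.

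For part 4, define
\[ \K(z,(y,g))=\limsup_{m\to\infty}\frac{\nu_z([y_1\ldots y_m,g])}{\nu([y_1\ldots y_m,g])}. \]
By martingale convergence this is a version of the density, and the Lipschitz bound follows from part 3. By part 1, $\rho\nu_z([y_1\ldots y_m,g])$ is the $\nu_z$-integral of the continuous function $\Phi_{y_1}$ over $[y_2\ldots y_m,g\psi_{y_1}]$, and the same holds for $\nu$. This gives $T$-invariance. By part 2, for a.e.\ $\zeta$ the equation $\cL\K(\cdot,\zeta)=\rho\K(\cdot,\zeta)$ holds on a countable dense set. The logarithms of both sides are locally Lipschitz, so it holds everywhere.
\end{proof}

\section{Amenability and recurrence}

We use two known results, for an arbitrary potential $\varphi$ as in Section 2. The first is the Perron-Frobenius-Ruelle theorem for the base (\cite{MU,Sa}). There are $\lambda_\varphi>0$, a probability measure $m$ and a function $h$ bounded away from $0$ and $\infty$ such that $L_\varphi^*m=\lambda_\varphi m$, $L_\varphi h=\lambda_\varphi h$, and $\lambda_\varphi^{-n}L_\varphi^nf\to h\int f\,dm$ uniformly for bounded Lipschitz functions $f$. In particular, every non-zero finite eigenmeasure and every positive, bounded Lipschitz eigenfunction belongs to $\lambda_\varphi$ and is a multiple of $m$ or $h$, respectively. The second is Stadlbauer's version of Kesten's criterion (\cite{St13}): if $\rho=\lambda_\varphi$, then $G$ is amenable.

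\begin{theorem}\label{thm:amenable}
In the setting of Theorem \ref{thm:main}, $G$ is amenable if and only if the measures of some limit family are all proportional. In this case there is a character $\chi$ such that $\varphi_\chi=\varphi\cdot(\chi\circ\psi)$ is a potential as in Section 2 with $\lambda_{\varphi_\chi}=\rho$. If $h_\chi$ and $m_\chi$ are its eigenfunction and its eigenprobability, then, for all $f\in\cC$ and $(x,g)\in X$,
\begin{equation}\label{eq:amen}
\lim_{n\to\infty}\frac{\cM_nf(x,g)}{Z_n}=\frac{h_\chi(x)}{h_\chi(\xi)\chi(g)}\sum_{\gamma\in G}\chi(\gamma)\int f(y,\gamma)\,dm_\chi(y).
\end{equation}
\end{theorem}

The averaging with an invariant mean in the proof goes back to Roblin (\cite{Ro}). It was used in \cite{DS1} to compute the pressure of amenable extensions, and that computation was extended to countable alphabets in \cite{GT,Sh}. The new point here is the convergence.

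\begin{proof}
Suppose first that a limit family and a character $\chi$ satisfy
\begin{equation}\label{eq:char}
\nu_z(\gamma A)=\chi(\gamma)\nu_z(A)\quad\text{for all }z,\gamma,A.
\end{equation}
Put $h_0(x)=\nu_{(x,\id)}(X_\id)$. This function is Lipschitz and bounded away from $0$ and $\infty$, and $h_0(\xi)=1$. By equivariance, $\nu_{(x,g)}=\chi(g)^{-1}\nu_{(x,\id)}$. So part 2 of Theorem \ref{thm:main} reads $L_{\varphi_\chi}h_0=\rho h_0$, and in particular $L_{\varphi_\chi}\1$ is bounded. Part 1 says that $\nu_{(x,\id)}|_{X_\id}$ is an eigenmeasure of $L_{\varphi_\chi}$. Hence $\lambda_{\varphi_\chi}=\rho$, and the family is given by the right hand side of \eqref{eq:amen}. As $\varphi$ and $\varphi_\chi$ define the same numbers $\cZ_n$, Kesten's criterion for $\varphi_\chi$ shows that $G$ is amenable.

If all $\nu_z$ are multiples of $\nu$, then $\nu(\gamma A)=\nu_{(\xi,\gamma^{-1})}(A)=\chi(\gamma)\nu(A)$ for some numbers $\chi(\gamma)>0$, which necessarily form a character. So \eqref{eq:char} holds and $G$ is amenable.

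Conversely, let $\mathfrak m$ be a right invariant mean on $G$. By the first paragraph, it suffices to find one character for which every limit family satisfies \eqref{eq:char}. Let $u$ be regular and $h$ excessive for $u$. By \eqref{eq:exc}, the function $g\mapsto\log(h(g\gamma)/h(g))$ is bounded for each $\gamma$, and we define $\log\chi_u(\gamma)$ as its mean. Invariance of $\mathfrak m$ makes $\chi_u$ a character. Jensen's inequality, applied to finite parts of the sum in \eqref{eq:exc}, shows that $\chi_u$ is excessive. Hence $\bar U_n^u(\gamma^{-1})/\bar U^u_n(\id)\to\chi_u(\gamma)$ by Corollary \ref{cor:ratio}.

If $u'$ is another regular word, then \eqref{eq:comp1} and \eqref{eq:U} give $\bar U^u_n(g)\le C\sum_{j\le N}\bar U^{u'}_{n+j}(g)$ with $C,N$ independent of $g$, and the same with $u$ and $u'$ exchanged. Therefore the character $\chi_u/\chi_{u'}$ is bounded, hence trivial, and $\chi=\chi_u$ does not depend on $u$. Lemma \ref{lem:local} now yields, for every limit family,
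\[ \nu_{(x,\id)}([v,\gamma g])=e^{\pm2C_\varphi r^{|v|}}\chi(\gamma)\,\nu_{(x,\id)}([v,g]). \]
Splitting into long cylinders removes the error, and equivariance gives \eqref{eq:char} for all $z$.
\end{proof}

We turn to recurrence. Varopoulos' theorem (\cite{Va}, \cite[Theorem 3.24]{Wo}) states that a finitely generated group which carries an irreducible recurrent random walk is virtually $\Z^d$ with $d\in\{0,1,2\}$. It requires neither symmetry nor moments.

\begin{theorem}\label{thm:recurrent}
In the setting of Theorem \ref{thm:main}, suppose that $T$ is conservative with respect to a measure $\nu\ne0$ which is finite on fibres and satisfies $\cL^*\nu=\lambda\nu$. Then $\lambda=\rho$ and $\sum_n\rho^{-n}\cZ_n=\infty$. Whenever this series diverges, every finitely generated subgroup of $G$ is virtually $\Z^d$ with $d\in\{0,1,2\}$.
\end{theorem}

\begin{remark}
The theorem applies in particular to the product of the Gibbs measure and the counting measure, which is the case conjectured in \cite[Remark 3.1]{St}. Two qualifications of the wording there are necessary. ``Ergodic'' has to be read as ``conservative and ergodic'', because the simple random walk on $\Z^3$ has no non-constant bounded harmonic functions and so defines an ergodic, dissipative map. One also has to pass to finitely generated subgroups, because $\mathbb Q$ carries a recurrent random walk (\cite{Du}).
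\end{remark}

\begin{proof}
Let $u$ be regular and $A=[u,\id]$. By conformality and transitivity, $\nu(A)>0$. By \eqref{eq:U},
\[ \nu(A\cap T^{-n}A)=\lambda^{-n}\int_A\cL^n\1_A\,d\nu \]
is comparable to $\lambda^{-n}U_n(\id)$. The left hand side is bounded, so $\lambda\ge\rho$. By conservativity it is not summable, so $\lambda=\rho$ and $\sum_n\rho^{-n}U_n(\id)=\infty$. By Lemma \ref{lem:compare}, the last condition is equivalent to $\sum_n\rho^{-n}\cZ_n=\infty$.

Assume now that these series diverge. We argue as in the classical case (cf.\ \cite[Theorem 7.8]{Wo}). Let $h$ be excessive and put
\[ P(g,g\gamma)=\frac{h(g\gamma)}{h(g)}\sum_{w\in\cB,\ \psi_w=\gamma}\rho^{-|w|}q(w). \]
This is a strictly positive substochastic matrix with $\sum_kP^k(\id,\id)=\sum_n\rho^{-n}U_n(\id)=\infty$. Hence it is stochastic and recurrent, and its positive superharmonic functions are constant. By \eqref{eq:exc}, the function $g\mapsto h(\gamma g)/h(g)$ is superharmonic, so $h$ is a character. Thus $P$ is a recurrent random walk on $G$ with full support. Its successive visits to a finitely generated subgroup form a recurrent random walk with full support on that subgroup, and Varopoulos' theorem applies.
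\end{proof}

\section{An example without ratio limits}

\begin{theorem}\label{thm:example}
There are a finitely generated group $G$, a symmetric probability measure $\mu$ on $G$ with $\mu(\id)>0$ and finite, generating support, and $s\in G$, such that $\mu^{*n}(s)/\mu^{*n}(\id)$ does not converge.
\end{theorem}

Take the full shift over the support of $\mu$, with $\varphi(x)=\mu(x_1)$ and $\psi(x)=x_1$. Then $p=1$ and $\cL^n\1_{X_s}(\xi,\id)=\mu^{*n}(s)$. So the subsequences in Theorem \ref{thm:main} cannot be avoided, even for symmetric extensions of Bernoulli shifts over finite alphabets.

In this section, $\|\sigma\|$ is the norm of convolution by $\sigma$ on $\ell^2$. We use Kesten's theorems (\cite{Ke}) in the following form. If $\sigma\ge0$ is symmetric and finitely supported and $\sigma(\id)>0$, then $\sigma^{*n}(\id)\le\|\sigma\|^n$ and $\sigma^{*n}(\id)^{1/n}\to\|\sigma\|$. If $\sigma$ is a probability with generating support, then $\|\sigma\|=1$ if and only if the group is amenable.

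The first ingredient is a corner of the spectral radius as a function of the weights. It reflects the degenerate phases on free products found by Cartwright (\cite{Ca}) and studied by Candellero and Gilch (\cite{CG}). We give a direct proof. Let $Q=A_1*A_2$ with $A_1=A_2=\Z^d$, let $\sigma$ be uniform on $\{-1,0,1\}^d$, and let $\sigma_i$ be its copy on $A_i$.

\begin{lemma}\label{lem:corner}
If $d$ is large, there is $\kappa>0$ such that $\Lambda(t)=\log\|e^t\sigma_1+e^{-t}\sigma_2\|$ satisfies $\Lambda(t)\ge\Lambda(0)+\kappa|t|$ for all real $t$.
\end{lemma}

\begin{proof}
We have $\sigma^{*n}(0)=c_n^d$, where $c_n\le1/3$ for $n\ge1$ and $c_n=O(n^{-1/2})$. So we can fix $d$ with $\sum_{n\ge1}(n+1)\sigma^{*n}(0)<1$. Let $\mathcal G=\sum_{n\ge0}\sigma^{*n}$, $c=1/\mathcal G(0)$ and $F=c\,\mathcal G$. Then $F>0$, $F(0)=1$ and $\sigma*F=F-c\delta_0$. As $\sum_x\mathcal G(x)^2=\sum_{n\ge0}(n+1)\sigma^{*n}(0)$ and $\mathcal G(0)\ge1$,
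\[ \tau:=\sum_{x\ne0}F(x)^2<1. \]
Each $y\in Q$ has a unique normal form $y_0y_1\cdots y_k$, $k\ge0$, where $y_0\in A_1$ and $y_1,\dots,y_k$ are non-trivial and lie alternately in $A_2$ and $A_1$. Put $f(y)=F(y_1)\cdots F(y_k)$ and $P_if(y)=\sum_s\sigma_i(s)f(ys)$. Then
\[ (P_1f(y),P_2f(y))=\begin{cases}(f(y),\,(1-c)f(y))&\text{if $k$ is even},\\ ((1-c)f(y),\,f(y))&\text{if $k$ is odd}.\end{cases} \]
Thus $f$ is a positive eigenfunction of $P_1+P_2$ with eigenvalue $2-c$, and Schur's test gives $e^{\Lambda(0)}\le2-c$.

For a cube $B\subset A_1$, let $f_B=f\1_{\{y_0\in B\}}$. Then $\|f_B\|_2^2=|B|\sum_k\tau^k$, and the points with even $k$ carry the fraction $1/(1+\tau)$ of this sum. On the support of $f_B$ we have $P_if_B=P_if$, unless $i=1$, $k=0$ and $y_0$ lies on the boundary of $B$. As $B$ grows, $\langle P_if_B,f_B\rangle/\|f_B\|_2^2$ therefore tends to $\alpha_i$, where
\[ \alpha_1=1-\frac{c\tau}{1+\tau}>\alpha_2=1-\frac{c}{1+\tau}>0,\qquad\alpha_1+\alpha_2=2-c. \]
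By convexity, $e^{\Lambda(t)}\ge\alpha_1e^t+\alpha_2e^{-t}\ge(2-c)e^{\kappa t}$ with $\kappa=(\alpha_1-\alpha_2)/(2-c)$. Exchanging the factors shows that $\Lambda$ is even, and the lemma follows.
\end{proof}

The second ingredient is a family of groups in which amenability can be switched on and off by arbitrarily small changes. Let $\F$ be free on $f_0,f_1,f_2$. Its normal subgroups form a compact metrisable space under pointwise convergence of indicator functions. The device of placing two lamps far apart is borrowed from diagonal products as in \cite{BZ}.

\begin{lemma}\label{lem:marked}
There is a non-empty compact set $\cN$ of normal subgroups of $\F$ in which both $\{K:\F/K\text{ is amenable}\}$ and its complement are dense.
\end{lemma}

\begin{proof}
For a group $H$ generated by $a,b$, let $K(H,k)$ be the kernel of the epimorphism $\F\to H\wr\Z$ which sends $f_0$ to the shift, $f_1$ to the lamp $a$ at site $0$, and $f_2$ to the lamp $b$ at site $k$. Let $\F_2$ be free on $a,b$, and put $K_\infty=K(\Z^2,0)$. A word of length less than $k$ never applies both $a$ and $b$ at the same site of $\F_2\wr\Z$. Hence it lies in $K(\F_2,k)$ if and only if the exponents of $f_0$ sum to zero and, for each position of the lamplighter, so do the exponents of $f_1$ and those of $f_2$ read at that position. This is also the condition for lying in $K_\infty$, so $K(\F_2,k)\to K_\infty$. Moreover, the derived series $(\F_2^{(j)})$ has trivial intersection, so $K_{j,k}:=K(\F_2/\F_2^{(j)},k)\to K(\F_2,k)$ as $j\to\infty$.

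Let $\cN$ be the closure of $\cN_0=\{K\subset K_\infty:\F/K\text{ is solvable}\}$, which contains $K_\infty$. If $K\in\cN_0$, then $K\cap K_{j,k}\in\cN_0$, and hence $K\cap K(\F_2,k)\in\cN$. The quotient by this subgroup maps onto $\F_2\wr\Z$ and is not amenable. Finally, $K\cap K(\F_2,k)\to K\cap K_\infty=K$ as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
For $(K_1,K_2)\in\cN^2$, let $\beta_i$ be the image in $\F/K_i$ of the uniform distribution on $\{\id,f_0^{\pm1},f_1^{\pm1},f_2^{\pm1}\}$, and let $\rho_i=\|\beta_i\|$. Define
\[ G=Q\times\F/K_1\times\F/K_2,\quad \mu_1=\sigma_1\otimes\beta_1\otimes\delta_\id,\quad\mu_2=\sigma_2\otimes\delta_\id\otimes\beta_2,\quad\mu=\tfrac12(\mu_1+\mu_2). \]
Then $\mu$ is symmetric, $\mu(\id)>0$, and its support is finite and generates $G$. Let $z_{n,k}\ge0$ be the coefficient of $x^ky^{n-k}$ in the polynomial $(x\sigma_1+y\sigma_2)^{*n}(\id)$. The function
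\[ \Lambda_n(t):=\frac1n\log(e^t\mu_1+e^{-t}\mu_2)^{*n}(\id)=\frac1n\log\sum_{k=0}^ne^{(2k-n)t}z_{n,k}\,\beta_1^{*k}(\id)\,\beta_2^{*(n-k)}(\id) \]
is convex. The number $D_n=\Lambda_n'(0)$ depends continuously on $(K_1,K_2)$, since it is determined by the elements of $K_1$ and $K_2$ of length at most $n$. Evaluation at $\id$ is a trace on the group algebra, so
\begin{equation}\label{eq:D}
D_n=\frac{\sum_s(\mu_1(s)-\mu_2(s))\,\mu^{*(n-1)}(s)}{2\sum_s\mu(s)\,\mu^{*(n-1)}(s)}.
\end{equation}
Since $\beta_i^{*k}(\id)=\rho_i^ke^{o(n)}$ uniformly in $k\le n$, we have
\[ \lim_{n\to\infty}\Lambda_n(t)=\log\|e^t\rho_1\sigma_1+e^{-t}\rho_2\sigma_2\|=\tfrac12\log(\rho_1\rho_2)+\Lambda(t+t_0),\qquad t_0=\tfrac12\log(\rho_1/\rho_2). \]
If $\F/K_1$ is amenable and $\F/K_2$ is not, then $t_0>0$. By convexity and Lemma \ref{lem:corner},
\[ \liminf_{n\to\infty}D_n\ge\lim_{n\to\infty}\frac{\Lambda_n(0)-\Lambda_n(-t_0)}{t_0}=\frac{\Lambda(t_0)-\Lambda(0)}{t_0}\ge\kappa. \]
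The bound $\kappa$ does not depend on $t_0$. If the roles of $K_1$ and $K_2$ are exchanged, then $\limsup_nD_n\le-\kappa$. By Lemma \ref{lem:marked}, the open sets
\[ \{(K_1,K_2):D_n>\kappa/2\text{ for some }n\ge N\},\qquad\{(K_1,K_2):D_n<-\kappa/2\text{ for some }n\ge N\} \]
are therefore dense in $\cN^2$ for each $N$. By Baire's theorem, some pair lies in all of them, and for this pair $(D_n)$ does not converge.

If $\mu^{*n}(s)/\mu^{*n}(\id)$ converged for every $s$ in the support of $\mu$, then so would $(D_n)$. Indeed, after division of numerator and denominator in \eqref{eq:D} by $\mu^{*(n-1)}(\id)$, both would converge, and the denominator is at least $2\mu(\id)$. This contradiction proves the theorem.
\end{proof}

\begin{remark}
The group in Theorem \ref{thm:example} is obtained by a category argument, and we do not know whether it can be chosen finitely presented. Nor do we know whether every non-amenable group has an extension, over an infinite alphabet, for which the subsequences in Theorem \ref{thm:main} are needed.
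\end{remark}

\begin{thebibliography}{99}\small
\bibitem{Av} A. Avez, Limite de quotients pour des marches al\'eatoires sur des groupes, \emph{C. R. Acad. Sci. Paris} 276 (1973).
\bibitem{BS} S. R. P. Bispo, M. Stadlbauer, The Martin boundary of an extension by a hyperbolic group, arXiv:2005.03723.
\bibitem{BZ} J. Brieussel, T. Zheng, Speed of random walks, isoperimetry and compression of finitely generated groups, \emph{Ann. of Math.} 193 (2021).
\bibitem{CG} E. Candellero, L. A. Gilch, Phase transitions for random walk asymptotics on free products of groups, \emph{Random Structures Algorithms} 40 (2012).
\bibitem{Ca} D. I. Cartwright, Some examples of random walks on free products of discrete groups, \emph{Ann. Mat. Pura Appl.} 151 (1988).
\bibitem{DU} M. Denker, M. Urba\'nski, On the existence of conformal measures, \emph{Trans. Amer. Math. Soc.} 328 (1991).
\bibitem{DGP} A. Dor-On, I. Gekhtman, P. Prudnikov, Space-time boundaries for random walks and their application to operator algebras, arXiv:2603.05967.
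\bibitem{DS1} R. Dougall, R. Sharp, Anosov flows, growth rates on covers and group extensions of subshifts, \emph{Invent. Math.} 223 (2021).
\bibitem{DS2} R. Dougall, R. Sharp, A non-symmetric Kesten criterion and ratio limit theorem for random walks on amenable groups, \emph{Int. Math. Res. Not.} (2024).
\bibitem{Du} R. M. Dudley, Random walks on abelian groups, \emph{Proc. Amer. Math. Soc.} 13 (1962).
\bibitem{Ge} P. Gerl, Wahrscheinlichkeitsma{\ss}e auf diskreten Gruppen, \emph{Arch. Math.} 31 (1978).
\bibitem{GT} J. Gomez, D. Terhesiu, Ratio limits and pressure function for group extensions of Gibbs Markov maps, arXiv:2507.08186.
\bibitem{Go} S. Gou\"ezel, Local limit theorem for symmetric random walks in Gromov-hyperbolic groups, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{Ja} J. Jaerisch, Recurrence and pressure for group extensions, arXiv:1205.4490.
\bibitem{Ke} H. Kesten, Symmetric random walks on groups, \emph{Trans. Amer. Math. Soc.} 92 (1959); Full Banach mean values on countable groups, \emph{Math. Scand.} 7 (1959).
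\bibitem{KKM} A. Korepanov, Z. Kosloff, I. Melbourne, Explicit coupling argument for non-uniformly hyperbolic transformations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 149 (2019).
\bibitem{La} S. P. Lalley, Regenerative representation for one-dimensional Gibbs states, \emph{Ann. Probab.} 14 (1986).
\bibitem{MU} R. D. Mauldin, M. Urba\'nski, Gibbs states on the symbolic space over an infinite alphabet, \emph{Israel J. Math.} 125 (2001).
\bibitem{Ro} T. Roblin, Un th\'eor\`eme de Fatou pour les densit\'es conformes avec applications aux rev\^etements galoisiens en courbure n\'egative, \emph{Israel J. Math.} 147 (2005).
\bibitem{Ru} D. Ruelle, Statistical mechanics of a one-dimensional lattice gas, \emph{Comm. Math. Phys.} 9 (1968).
\bibitem{Sa} O. Sarig, Existence of Gibbs measures for countable Markov shifts, \emph{Proc. Amer. Math. Soc.} 131 (2003).
\bibitem{Sh} R. Sharp, Gurevi\v{c} pressure and equidistribution for amenable extensions of countable state Markov shifts, arXiv:2510.15663.
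\bibitem{Shw} O. Shwartz, Thermodynamic formalism for transient potential functions, \emph{Comm. Math. Phys.} 366 (2019).
\bibitem{St13} M. Stadlbauer, An extension of Kesten's criterion for amenability to topological Markov chains, \emph{Adv. Math.} 235 (2013).
\bibitem{St} M. Stadlbauer, On conformal measures and harmonic functions for group extensions, arXiv:1712.02041.
\bibitem{Va} N. Th. Varopoulos, Th\'eorie du potentiel sur des groupes et des vari\'et\'es, \emph{C. R. Acad. Sci. Paris} 302 (1986).
\bibitem{Wo} W. Woess, \emph{Random Walks on Infinite Graphs and Groups}, Cambridge University Press, 2000.
\bibitem{Wo2} W. Woess, Some old and basic facts about random walks on groups, arXiv:2209.00319.
\end{thebibliography}

\end{document}
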